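# The memory cost of confidence in heavy-tailed mean estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** With unlimited memory, the mean of a distribution on $\mathbb R^d$ with covariance at most $I$ can be estimated to error $\alpha$, with probability $1-\delta$, from $O((d+\log\frac1\delta)/\alpha^2)$ samples. This is the sub-Gaussian rate. The best known one-pass method with linear memory, clipped SGD, is guaranteed to succeed with $O((d+\sqrt d\log\frac1\delta)/\alpha^2)$ samples. We determine the one-pass sample complexity up to logarithmic factors. With memory $M\ge d$ it is
$$\alpha^{-2}\Big(d+\big(1+(d^2/M)^{1/3}\big)\log\tfrac1\delta\Big).$$
So linear memory cannot achieve the sub-Gaussian rate at all confidence levels, but it can improve the coefficient $d^{1/2}$ to $d^{1/3}$.

## 1. Problem and results

For $1\le r\le d$ and $D\ge\sigma$, let $\mathcal P(\sigma,r,D)$ be the set of laws on $\mathbb R^d$ whose mean $\mu$ and covariance $\Sigma$ satisfy
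$$|\mu|\le D,\qquad \Sigma\preceq\sigma^2I,\qquad \operatorname{tr}\Sigma\le r\sigma^2 .$$
No higher moments are assumed.

A *one-pass algorithm with $M$ bits* reads i.i.d. samples $X_1,\dots,X_n$ and keeps a state $S_t=F_t(S_{t-1},X_t,\omega)$ in a set of size $2^M$. Its output $\hat\mu$ is a function of $(S_n,\omega)$. The maps $F_t$ are arbitrary measurable maps, and $\omega$ is read-only randomness independent of the data. The algorithm is *$(\alpha,\delta)$-accurate* on a class if $\Pr(|\hat\mu-\mu|>\alpha)\le\delta$ for every law in it.

Throughout, $k=\log(1/\delta)\ge2$. All constants, including those hidden in $\lesssim$, are absolute.

### Previous results

**Unrestricted memory.** Lugosi and Mendelson [1] attained the optimal sub-Gaussian sample size $(\sigma^2/\alpha^2)(r+k)$. Hopkins [2] did so in polynomial time. Depersin and Lecué [3] did so in nearly linear time, storing $O(dk)$ numbers. Zhang et al. [4] recently obtained the analogous rate in stochastic convex optimization, with unrestricted internal computation.

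**Linear memory.** Gorbunov et al. [5] developed high-probability analyses of gradient clipping under finite variance. Tsai et al. [6] studied heavy-tailed estimation with $O(d)$ stored numbers and obtained the leading term $(\sigma^2/\alpha^2)rk$. Das et al. [7], building on Catoni and Giulini [8], improved it to
$$(\sigma^2/\alpha^2)(r+k\sqrt r)\tag{1}$$
up to a $\log\log n$ term. Liu [9] removed that term in his analysis of clipped SGD. Bound (1) is sub-Gaussian when $k\lesssim\sqrt r$, which is also the regime of Lee and Valiant [10]. The near-linear-memory robust estimator of [11] uses $\tilde O(d^2)$ samples.

**Lower bounds.** Wu, Wang and Deng [12] show that sample-optimal Gaussian mean estimation needs order $d\log d$ bits. To my knowledge, no earlier result excludes a sub-Gaussian estimator with $\tilde O(d)$ memory, and none improves the exponent in (1) with that memory.

### New results

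**Theorem 1 (algorithm).** Let $0<\alpha\le\sigma$, $s\ge d$ and $\Lambda=\lceil\log_2(D/\alpha)\rceil$. There is a one-pass algorithm that is $(\alpha,\delta)$-accurate on $\mathcal P(\sigma,r,D)$, uses
$$n\lesssim\frac{\sigma^2}{\alpha^2}\Big(r+k+k\Big(\frac{r^2}{s}\Big)^{1/3}\Big)+\Lambda\big(k+\log(\Lambda+1)\big)$$
samples, and stores $O(s)$ numbers of $O(\log(ndD/\alpha))$ bits each.

When $D=\sigma$, the last term is absorbed by the first. The algorithm runs in polynomial time given read-only access to Gaussian matrices. A non-explicit variant has the same bounds and stores all the randomness it reuses.

**Theorem 2 (lower bound).** There is $c>0$ with the following property. Let $\alpha\le c\sigma$, $M\ge r$ and $\vartheta=(r^2/M)^{1/3}$. Every one-pass algorithm with $M$ bits that is $(\alpha,\delta)$-accurate on $\mathcal P(\sigma,r,\sigma)$ has
$$n\ge c\,\frac{\sigma^2}{\alpha^2}\Big(r+k+\frac{k\,\vartheta}{\log(2+\vartheta)}\Big).$$

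**Corollary 3.** For $\alpha\le c\sigma$, the memory needed to attain the sample size $O((\sigma^2/\alpha^2)(d+k))$ on $\mathcal P(\sigma,d,\sigma)$ is
$$d+\frac{\min(k,d)^3}{d}$$
bits, up to factors polylogarithmic in $dk\sigma/\alpha$.

*Proof.* For sufficiency, take this value as $s$ in Theorem 1.

For necessity, consider point masses at $2^d$ points of the ball of radius $\sigma$ with pairwise distances above $2\alpha$. For each $\omega$ there are at most $2^M$ outputs, so $2^{M-d}\ge1-\delta$. Hence the integer $M$ is at least $d$. Theorem 2 now gives $\vartheta\lesssim(1+d/k)\log(2+d/k)$, which rearranges to the claim. ∎

Thus, up to logarithms, linear memory gives sub-Gaussian estimation exactly up to $\log(1/\delta)\approx d^{2/3}$. At $\delta=e^{-d}$, memory $\Omega(d^2)$ is necessary.

Theorem 2 also applies to memory-bounded stochastic gradient methods, through the objective $\frac12|\theta-\mu|^2$ with gradient oracle $\theta-X$.

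### Ideas and credit

The key idea of [5] is to clip at a level tied to the current radius and the horizon, separate the bias from a martingale term, keep the state in a bounded region by induction, and restart with half the radius. We apply this to a larger state, which includes small sketches of the empirical second moment. A batch is dropped if it raises a barrier function of these sketches too much.

That second moments certify means is a principle from robust statistics [13]. Sketches of the operator norm are studied in [14], and our barrier is in the spirit of [15].

The lower bound shows that a small-memory algorithm cannot rule out hidden outliers with exponentially high confidence. It accounts for information one state at a time, in the spirit of [16], using an auxiliary law in which the hidden direction is generated from pure-noise data.

## 2. Standard tools

Write $\|\cdot\|$ for the operator norm and $\lambda_1\ge\lambda_2\ge\cdots$ for eigenvalues. A *density matrix* is positive semidefinite with trace one. Let $\operatorname{clip}(x,\lambda)=\min(1,\lambda/|x|)\,x$.

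**(T1) Concentration [17].** If $f$ is an $L$-Lipschitz function of a standard Gaussian vector, then $\operatorname{Var}f\le L^2$ and $\Pr(f\ge\mathbb Ef+t)\le e^{-t^2/(2L^2)}$. Also, $\Pr(\chi^2_\nu\le\nu/2)\le e^{-\nu/16}$.

**(T2) Chevet–Gordon [18].** For an $m\times d$ standard Gaussian matrix $g$ and $\Gamma\succeq0$, we have $\mathbb E\|g\Gamma^{1/2}\|\le\sqrt{\operatorname{tr}\Gamma}+\sqrt{m\|\Gamma\|}$.

**(T3) Talagrand [19].** Any law $\nu$ can be coupled to the standard Gaussian law $\gamma$ so that $\mathbb E|X-X'|^2\le2\,\mathrm{KL}(\nu\|\gamma)$.

**(T4) Nelson [20].** Suppose that, under $\mathsf G$, the centered vectors $(X,U)$ consist of i.i.d. Gaussian coordinate pairs with correlation $\rho$. Then $\mathbb E f(X)g(U)\le\|f\|_2\|g\|_{1+\rho^2}$.

For another law $\mathsf Q$, take $f=(d\mathsf Q_X/d\mathsf G_X)^{1/2}$ and $g=(d\mathsf Q_U/d\mathsf G_U)^{1/(1+\rho^2)}$ in (T4). The variational formula for relative entropy gives
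$$\tfrac12\mathrm{KL}(\mathsf Q_X\|\mathsf G_X)+\tfrac1{1+\rho^2}\mathrm{KL}(\mathsf Q_U\|\mathsf G_U)\le\mathrm{KL}(\mathsf Q\|\mathsf G).$$
By the chain rule,
$$\mathrm{KL}(\mathsf Q_X\|\mathsf G_X)\le2\,\mathrm{KL}(\mathsf Q_{X|U}\|\mathsf G_{X|U})+2\rho^2\,\mathrm{KL}(\mathsf Q_U\|\mathsf G_U).\tag{2}$$
Here and below, conditional divergences are averaged under the first law. By translation, (2) also holds when $\mathsf G$ has nonzero mean.

## 3. The basic estimator

**Proposition 4.** Let $1\le J\le r$ and $B\ge1$ be integers, and let $N=8JB$. Let $\xi_1,\dots,\xi_N$ be i.i.d. with $\mathbb E\xi\xi^\top\preceq I$ and $\mathbb E|\xi|^2\le r$. There is a one-pass estimator that stores $O(d+J+J^3/r)$ numbers and is within $C_1\sqrt{r/N}$ of $\mathbb E\xi$ with probability at least $1-7e^{-J}$.

This proposition does not require $r\le d$. For a large absolute constant $C_0\ge1$, set
$$\Theta=r/J,\qquad m=2\lceil J/\Theta\rceil,\qquad p=\lceil256J/m\rceil,\qquad K=C_0\,pB\Theta .$$
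Then
$$2J/\Theta\le m\le2J,\qquad 256J\le pm\le258J,\qquad r/m\le\Theta^2 .\tag{3}$$
For a symmetric $m\times m$ matrix $P$, define
$$\Psi(P)=\min_{\tau>\lambda_1(P)}\Big\{\tau-K\log\det\frac{\tau I-P}{mK}\Big\}.$$

**Algorithm.** Draw independent $m\times d$ matrices $G_1,\dots,G_p$ with i.i.d. $\mathcal N(0,1/m)$ entries. Start with $P_1=\dots=P_p=0$. Split the stream into $8J$ batches of $B$ samples.

1. For each sample, put $x_t=\operatorname{clip}(\xi_t,\sqrt N)$ and $y_{ti}=G_ix_t$. Add $y_{ti}y_{ti}^\top-(|y_{ti}|^2/m)I$ to $P_i$, for every $i$.
2. At the end of a batch, *keep* it if $\sum_i\Psi(P_i)$ rose by at most $K$ during the batch. Otherwise restore the $P_i$ to their values before the batch.
3. Output the average of the $x_t$ in the kept batches, or $0$ if none is kept.

The state consists of two vector sums, a counter, and two copies of each $P_i$. This is $O(d+pm^2)=O(d+J+J^3/r)$ numbers.

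Let $x$ denote a clipped sample, and put $\nu=\mathbb Ex$ and $\Gamma=\mathbb Exx^\top$. Then $|x|^2\le N$, $\Gamma\preceq I$ and $\operatorname{tr}\Gamma\le r$. By Cauchy–Schwarz and Markov's inequality,
$$|\nu-\mathbb E\xi|\le\sup_{|u|=1}\mathbb E\big[|\langle u,\xi\rangle|\mathbf 1_{|\xi|>\sqrt N}\big]\le\sqrt{r/N}.\tag{4}$$

### 3.1 The barrier

**Lemma 5.**

(i) $\Psi(0)=mK$, $\Psi(P+aI)=\Psi(P)+a$, and $|\Psi(P)-\Psi(P')|\le\|P-P'\|$.

(ii) If $\operatorname{tr}P=0$, then $\lambda_1(P)\le2\Psi(P)$.

(iii) There is a density matrix $Y(P)$ such that, whenever $q=y^\top Y(P)y\le K/2$,
$$\Psi(P+yy^\top)\le\Psi(P)+q+q^2/K.$$

*Proof.* The objective is strictly convex in $\tau$ and tends to infinity at both ends of its domain. Let $\tau$ be its minimizer. The first-order condition says that $Y(P)=K(\tau I-P)^{-1}$ has trace one.

The two identities in (i) are immediate. The Lipschitz bound follows from the second identity and the monotonicity of $\Psi$ in the semidefinite order.

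For (ii), we have $\tau>\lambda_1(P)\ge0$. The AM–GM inequality gives $\Psi(P)\ge\tau-mK\log(\tau/(mK))\ge(1-1/e)\tau$.

For (iii), the same $\tau$ is feasible for $P+yy^\top$ because $q<K$. By the matrix determinant lemma, the objective rises by $-K\log(1-q/K)\le q+q^2/K$. ∎

### 3.2 Most batches are kept

For a tuple $Y=(Y_1,\dots,Y_p)$ of density matrices, put
$$q_i=(G_ix)^\top Y_i(G_ix),\qquad Q_Y=\frac1p\sum_iq_i .$$
Let $Q_0$ be $Q_Y$ for the choice $Y_i=I/m$.

**Lemma 6.** With probability at least $1-e^{-J}$ over $G$, the following hold simultaneously for all $Y$:
$$\text{(a) }\ \mathbb E_x(Q_Y-Q_0)\le40\Theta,$$
$$\text{(b) }\ \mathbb E_x\Big(\sqrt{Q_Y}-\frac{|x|}{\sqrt m}\Big)^2\le196\Theta,\qquad \text{(c) }\ \mathbb E_x\,\frac1p\sum_i\frac{q_i^2}{q_i+K}\le196\Theta .$$

*Proof.* Write $G_i=g_i/\sqrt m$ and $\zeta=\sqrt{\operatorname{tr}\Gamma/m}$, so that $\zeta\le\Theta$. Define $U\ge U'\ge0$ by
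$$U^2=\frac1p\sum_i\|G_i\Gamma^{1/2}\|^2,\qquad U'^2=\frac1{pm}\sum_i\|G_i\Gamma^{1/2}\|_F^2 .$$
Both are $(pm)^{-1/2}$-Lipschitz in $g$. By (T1) and (T2), $\mathbb EU\le\sqrt{(\zeta+1)^2+1}\le\zeta+2$. Since $\mathbb EU'^2=\zeta^2$ and $\operatorname{Var}U'\le1$, we have $\mathbb EU'\ge\zeta-1$. So, except with probability $2e^{-pm/2}$,
$$U\le\zeta+3\le4\Theta,\qquad U'\ge\zeta-2 .$$
On this event $\mathbb E_x(Q_Y-Q_0)\le U^2-U'^2\le5\cdot8\Theta$. This proves (a).

The left sides of (b) and (c) are convex in $Y$. It therefore suffices to treat $Y_i=u_iu_i^\top$ with unit vectors $u_i$. Put $z_i=\langle u_i,G_ix\rangle$, and give $\mathbb R^p$ the norm $|z|_*^2=p^{-1}\sum_iz_i^2$. Each left side has the form $F_u^2$, where $F_u=(\mathbb E_x\varphi^2)^{1/2}$ and, respectively,
$$\varphi=|z|_*-\frac{|x|}{\sqrt m}\qquad\text{or}\qquad\varphi=\Big|\Big(z_i^2\big/\sqrt{z_i^2+K}\Big)_{i\le p}\Big|_* .$$
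Both functions are $2$-Lipschitz in $z$ for $|\cdot|_*$. Since $\Gamma\preceq I$, it follows that $F_u$ is $2(pm)^{-1/2}$-Lipschitz in $g$. It also follows that
$$|F_u-F_{u'}|\le2U\max_i|u_i-u_i'|.\tag{5}$$

For fixed $u$ and $x$, the $z_i$ are i.i.d. $\mathcal N(0,|x|^2/m)$. In case (b), the inequality $(\sqrt a-1)^2\le(a-1)^2$ gives $\mathbb E_GF_u^2\le2r/(pm)\le\Theta$. In case (c), using $\mathbb E|x|^4\le Nr$ and (3), we get $\mathbb E_GF_u^2\le3Nr/(m^2K)\le\Theta$. By (T1),
$$\Pr(F_u>6\sqrt\Theta)\le e^{-25\Theta pm/8}.$$

Take a $\Theta^{-1/2}$-net of each unit sphere. The product net has at most $(3\sqrt\Theta)^{pm}\le e^{2\Theta pm}$ points. So in each case, $F_u\le6\sqrt\Theta$ on the whole net, except with probability $e^{-pm}$. By (5), $F_u\le14\sqrt\Theta$ for all $u$.

The total failure probability is at most $2e^{-pm/2}+2e^{-pm}\le e^{-J}$. ∎

**Lemma 7.** Fix $G$ satisfying Lemma 6, and fix any values of the $P_i$ at the start of a batch. If $C_0$ is large enough, then with probability at least $3/4$ the sum $\sum_i\Psi(P_i)$ rises by at most $K/2$ during the batch.

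*Proof.* Let $Y^t=(Y(P_i))_i$ be evaluated just before sample $t$. It is determined by the past, so Lemma 6 applies conditionally. Let $q_{ti}$ and $Z_t=Q_{Y^t}-Q_0$ be evaluated at $x_t$. If every $q_{ti}\le K/2$, Lemma 5 bounds the rise by
$$p\sum_tZ_t+\sum_{t,i}q_{ti}^2/K.\tag{6}$$

By (c) and Markov's inequality, $\sum_{t,i}q_{ti}^2/(q_{ti}+K)<K/6$ except with probability $O(1/C_0)$. On this event every $q_{ti}<K/2$, and the second term of (6) is at most $K/4$.

For the first term, put $w=|x_t|/\sqrt m$, $a=\sqrt{Q_{Y^t}}-w$ and $a'=\sqrt{Q_0}-w$. Then
$$Z_t=(a^2-a'^2)+2w(a-a').$$
By (b), the first part has conditional absolute mean $O(\Theta)$. Since $w^2\le N/m\le4B\Theta$, the second part has conditional second moment $O(B\Theta^2)$.

Center both parts. Use the triangle inequality for the first, and orthogonality of martingale differences for the second. This gives
$$\mathbb E\Big|\sum_t(Z_t-\mathbb E_{t-1}Z_t)\Big|\lesssim B\Theta .$$
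By (a), $\sum_t\mathbb E_{t-1}Z_t\le40B\Theta$. Hence $\mathbb E(p\sum_tZ_t)_+\lesssim K/C_0$. So the first term of (6) is at most $K/4$ except with probability $O(1/C_0)$. ∎

### 3.3 The sketches certify the second moment

**Lemma 8.** Fix $A\succeq0$, and let $P_i=G_iAG_i^\top-m^{-1}\operatorname{tr}(G_iAG_i^\top)I$. With probability at least $1-e^{-8J}$,
$$\sum_i\lambda_1(P_i)\ge p\|A\|/8 .$$

*Proof.* Write $A=avv^\top+A'$, where $a=\|A\|$, $|v|=1$ and $A'v=0$. Then $G_iAG_i^\top=agg^\top+H$, where $g=G_iv$ is independent of $H=G_iA'G_i^\top$.

Let $\Pi$ project onto the span of $m/2$ leading eigenvectors of $H$. Testing with $\Pi g/|\Pi g|$ gives the first inequality below, and interlacing gives the second:
$$\lambda_1(agg^\top+H)\ge a|\Pi g|^2+\lambda_{m/2}(H),\qquad\lambda_{m/2+1}(agg^\top+H)\le\lambda_{m/2}(H).$$
So $\lambda_1(P_i)-\lambda_{m/2+1}(P_i)\ge a|\Pi g|^2$. Since $P_i$ has trace zero, $\lambda_1(P_i)+\lambda_{m/2+1}(P_i)\ge0$. Therefore $2\lambda_1(P_i)\ge a|\Pi g|^2$.

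Summed over $i$, the variables $m|\Pi g|^2$ form a $\chi^2_{pm/2}$ variable. By (T1), it is at least $pm/4$ except with probability $e^{-pm/32}\le e^{-8J}$. ∎

### 3.4 Proof of Proposition 4

To allow for rounding, we use only two properties of step 2. A batch with exact rise at most $K/2$ is kept, and a kept batch has exact rise at most $2K$.

For a set $\mathcal K$ of batches, define
$$A_{\mathcal K}=\sum x_tx_t^\top,\qquad Z_{\mathcal K}=\sum(x_t-\nu),\qquad V_{\mathcal K}=A_{\mathcal K}+N\Gamma,$$
where the sums run over the samples in those batches. Let $\mathcal K^*$ be the kept set.

*Size of the kept set.* By Lemmas 6 and 7 and the Azuma–Hoeffding inequality, $|\mathcal K^*|\ge4J$ except with probability $2e^{-J}$.

*Operator norm.* At the end of the run, $\sum_i\Psi(P_i)\le pmK+16JK\le2pmK$. By Lemma 5, $\sum_i\lambda_1(P_i)\le4pmK$. Condition on the data and apply Lemma 8 to all $2^{8J}$ matrices $A_{\mathcal K}$. Except with probability $e^{-J}$,
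$$\|A_{\mathcal K^*}\|\le32mK\lesssim N\Theta .$$

*Trace.* Since $|x|^2\le N$, we have $\mathbb Ee^{|x|^2/N}\le e^{2r/N}$. So $\sum_{t\le N}|x_t|^2\le N(2r+J)$ except with probability $e^{-J}$. On this event, $\operatorname{tr}V_{\mathcal K}\le4Nr$ for every $\mathcal K$.

*Deviation.* We use the method of mixtures [21]. The inequality $e^{a-a^2/2}\le1+a+a^2/2$ holds for all real $a$. For fixed $\mathcal K$ and $\theta$, it gives
$$\mathbb E\exp\big(\langle\theta,Z_{\mathcal K}\rangle-\tfrac12\theta^\top V_{\mathcal K}\theta\big)\le1 .$$
Integrate over $\theta\sim\mathcal N(0,I/\rho)$ with $\rho=N\Theta$:
$$\mathbb E\Big[\det(I+V_{\mathcal K}/\rho)^{-1/2}\exp\big(\tfrac12Z_{\mathcal K}^\top(V_{\mathcal K}+\rho I)^{-1}Z_{\mathcal K}\big)\Big]\le1 .$$
Apply Markov's inequality and a union bound. Except with probability $2^{8J}e^{-7J}\le e^{-J}$, every $\mathcal K$ satisfies
$$|Z_{\mathcal K}|^2\le(\|V_{\mathcal K}\|+\rho)\big(\operatorname{tr}V_{\mathcal K}/\rho+14J\big).$$

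Together these bounds give $|Z_{\mathcal K^*}|^2\lesssim N\Theta J=Nr$. At least $N/2$ samples are kept. With (4), the error is $O(\sqrt{r/N})$, except with probability $5e^{-J}$.

*Finite precision.* By (T1), $\sum_i\|G_i\|_F^2\le4pd$ except with probability $e^{-J}$. On this event all stored numbers are bounded by a polynomial in $Nd$.

Round each update to a grid of spacing $(Nd)^{-C}$, for a large constant $C$. By Lemma 5(i), each computed rise is within $K/2$ of the exact rise for the same kept batches. So both properties of step 2 hold. Rounding the vector sums adds at most $1/N$ to the error. Hence $O(\log(Nd))$ bits per number suffice.

*Storing the randomness (optional).* We use Newman's argument [22]. Replace $x_t$ by $(1-1/N)x_t$ rounded to the grid. This preserves the bounds on $|x|$ and $\Gamma$, and moves $\nu$ by $O(1/N)$. Round the target $\mathbb E\xi$ to the grid as well.

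There are now only $\exp(\operatorname{poly}(N,d))$ pairs of an input sequence and a target. By Hoeffding's inequality and a union bound, there is a list of $e^{2J}\operatorname{poly}(N,d)$ values of $G$ with the following property. For every pair, the fraction of the list that fails exceeds the Gaussian failure probability by at most $e^{-J}$. A random index into this list takes $O(J+\log(Nd))$ bits.

The total failure probability is at most $7e^{-J}$. ∎

## 4. Proof of Theorem 1

Run stages $j=\Lambda,\dots,1$, starting from the center $c=0$. Stage $j$ assumes $|c-\mu|\le\Delta:=2^j\alpha$. It will produce a center within $\Delta/2$ of $\mu$, with conditional failure probability at most $e^{-k_j}$, where $k_j=k+2\log(j+1)$. These probabilities sum to less than $\delta$.

**One stage.** Put
$$\varsigma^2=\sigma^2+\Delta^2,\qquad r_j=\frac{r\sigma^2+\Delta^2}{\varsigma^2}\in[1,r],$$
$$J=32\big\lceil\min\{k_j,\,r_j,\,(sr_j)^{1/3}\}\big\rceil,\qquad L=40\lceil k_j/J\rceil .$$
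The vector $\xi=(X-c)/\varsigma$ satisfies the hypotheses of Proposition 4 with trace parameter $32\lceil r_j\rceil$. So a run of $N\lesssim r_j\varsigma^2/\Delta^2$ samples estimates $\mu$ within $\Delta/20$, except with probability $7e^{-J}$. By the choice of $J$, it stores $O(s)$ numbers.

Make $L$ independent runs in sequence, with outputs $\hat\mu_1,\dots,\hat\mu_L$. Combine them by clipped steps:
$$\theta_0=c,\qquad\theta_\ell=\theta_{\ell-1}+\operatorname{clip}(\hat\mu_\ell-\theta_{\ell-1},h),\qquad h=2\Delta/L\le\Delta/20 .$$
The new center is $\theta_L$.

Since $J\ge32$, the probability that more than $L/20$ runs fail is at most
$$2^L(7e^{-J})^{L/20}\le e^{-JL/40}\le e^{-k_j}.$$
Suppose at most $L/20$ runs fail, and let $e_\ell=|\theta_\ell-\mu|$. Any step increases the error by at most $h$. If run $\ell$ succeeds and $e_{\ell-1}\ge\Delta/4$, the step has length $h$. Convexity of the norm then gives
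$$e_\ell\le e_{\ell-1}-h\,\frac{e_{\ell-1}-\Delta/20}{e_{\ell-1}+\Delta/20}\le e_{\ell-1}-\frac{2h}3 .$$

If $e_\ell\ge\Delta/4$ for all $\ell<L$, we would get $e_L\le\Delta(1-\frac{19}{15}+\frac1{10})<0$. So there is a last $\ell<L$ with $e_\ell<\Delta/4$. It follows that
$$e_L\le\Delta/4+h+Lh/20\le0.4\,\Delta .$$
The remaining $0.1\Delta$ covers rounding of the $\theta_\ell$.

**Sample count.** Stage $j$ uses
$$LN\lesssim\frac{\varsigma^2}{\Delta^2}\Big(r_j+k_j+k_j(r_j^2/s)^{1/3}\Big)$$
samples. Put $u=\sigma/\Delta$, so that $\varsigma^2/\Delta^2=1+u^2$. Then
$$(1+u^2)r_j=1+ru^2,\qquad(1+u^2)r_j^{2/3}\le1+u^2+r^{2/3}(u^{4/3}+u^2).$$
Because $\alpha\le\sigma$, both $u^2$ and $u^{4/3}$ are at most $2^{-4j/3}\sigma^2/\alpha^2$. Hence
$$LN\lesssim k_j+2^{-4j/3}\frac{\sigma^2}{\alpha^2}\Big(r+k_j+k_j(r^2/s)^{1/3}\Big).$$
Summing over $j$ proves the theorem. ∎

## 5. The lower bound

### 5.1 Hidden outliers

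Fix an integer $b\ge2$, and put $h=d^{-1/2}$ and $\eta=b/d$. Split time into groups of $b$ steps. Independently in each group, choose one index uniformly at random, called the *outlier*. Set $\beta_t=(b-1)h$ at the outlier and $\beta_t=-h$ elsewhere.

Then $\mathbb E\beta=0$, and each group has $\sum\beta_t^2\le b\eta$. Writing $\beta_{<t}=(\beta_1,\dots,\beta_{t-1})$, we also have
$$\mathbb E\,\beta\beta^\top\preceq\eta I,\qquad\mathbb E\big[\beta_t^2\,\beta_{<t}\beta_{<t}^\top\big]\preceq\eta^2I.\tag{7}$$

The first bound holds because one group has covariance $h^2(bI-\mathbf 1\mathbf 1^\top)$.

For the second, the event that $t$ is not the outlier contributes at most $h^2\eta I$. Given that $t$ is the outlier, the earlier part of its group is a fixed vector of squared norm at most $\eta$, and the earlier groups remain independent and centered. This event therefore contributes at most $b^{-1}(b-1)^2h^2\eta I$. The two contributions sum to at most $\eta^2I$.

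We compare two laws for the stream.

* Under the *null* law, the $X_t$ are independent $\mathcal N(0,I)$.
* Under the *planted* law with parameters $(\beta,v)$, they are independent $\mathcal N(\beta_tv,(1-\beta_t^2)I)$.

**Lemma 9.** Let $T$ be a multiple of $b$ with $T\eta\le1/4$. Run a deterministic $M$-bit algorithm for $T$ steps from a fixed state. Let $\mathsf P_0$ and $\mathsf P_{\beta,v}$ be the null and planted laws of its final state. For $V\sim\mathcal N(0,I_d)$ independent of $\beta$,
$$\mathbb E_{\beta,V}\,\mathrm{KL}(\mathsf P_0\,\|\,\mathsf P_{\beta,V})\le8\eta M .$$

*Proof.* Let $X_0,X_1,\dots,X_T,W$ be independent standard Gaussian vectors. Let $S_t$ be the state of the algorithm after reading $X_1,\dots,X_t$. The vectors $X_0$ and $W$ are auxiliary.

**Step 1: couplings.** Apply (T3) to the law of $(X_1,\dots,X_t)$ given $S_t$. We obtain a standard Gaussian tuple $(X_1^t,\dots,X_t^t)$ that is independent of $S_t$ and satisfies
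$$\sum_{i=1}^t\mathbb E|X_i-X_i^t|^2\le2H(S_t)\le2M .$$
These couplings do not depend on $\beta$. We take them independent of $(X_0,W)$.

Let $R_t=\sum_{i=1}^t\beta_i(X_i-X_i^t)$ and $\epsilon_t=\mathbb E[\,|R_t|^2\mid\beta\,]$. By (7),
$$\mathbb E\,\epsilon_T\le2\eta M,\qquad\mathbb E[\beta_t^2\epsilon_{t-1}]\le2\eta^2M.\tag{8}$$

**Step 2: generating $V$ from null data.** Fix $\beta$, and put
$$\beta_0=\tfrac12,\qquad U_t=\sum_{i=0}^t\beta_iX_i,\qquad w^2=1-\sum_{i=0}^T\beta_i^2\ge\tfrac12 .$$
Define two laws of $(X_0,\dots,X_T,V)$:
$$\mathsf G:\ V=U_T+wW,\qquad\qquad\mathsf Q:\ V=U_T-R_T+wW .$$
Under both, the data are null and $V$ is standard Gaussian. Under $\mathsf Q$, the vector $V$ is independent of $S_T$. Under $\mathsf G$, the law of $X_t$ given $V$ is $\mathcal N(\beta_tV,(1-\beta_t^2)I)$, exactly as in the planted model.

Joint convexity of relative entropy, together with the formula for two shifted Gaussians, gives
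$$\kappa:=\mathrm{KL}(\mathsf Q\|\mathsf G)\le\frac{\epsilon_T}{2w^2}\le\epsilon_T,\qquad I(U_t;S_t)\le\frac{\epsilon_t}{2\beta_0^2}=2\epsilon_t.\tag{9}$$
For the second bound, note that given $S_t$, the vector $U_t-R_t$ has the unconditional law of $U_t$. Both vectors contain the independent summand $\beta_0X_0$.

**Step 3: one state at a time.** Let $\mathsf P$ be the joint planted law with $V\sim\mathcal N(0,I)$. The state $S_t$ is a function of $(S_{t-1},X_t)$, and $\mathsf P_{X_t|S_{t-1},V}=\mathsf G_{X_t|V}$. Data processing and the chain rule give
$$\mathrm{KL}(\mathsf Q_{S_t,V}\|\mathsf P_{S_t,V})\le\mathrm{KL}(\mathsf Q_{S_{t-1},V}\|\mathsf P_{S_{t-1},V})+c_t,$$
where $c_t=\mathrm{KL}(\mathsf Q_{X_t|S_{t-1},V}\|\mathsf G_{X_t|V})$. The divergence is zero at $t=0$. Since $V$ and $S_T$ are independent under $\mathsf Q$,
$$\mathbb E_V\,\mathrm{KL}(\mathsf P_0\|\mathsf P_{\beta,V})=\mathrm{KL}(\mathsf Q_{S_T,V}\|\mathsf P_{S_T,V})\le\sum_{t=1}^Tc_t.\tag{10}$$

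**Step 4: bounding $c_t$.** Abbreviate $U=U_{t-1}$, $S=S_{t-1}$, $X_{<t}=(X_0,\dots,X_{t-1})$ and $a=\sum_{i=0}^{t-1}\beta_i^2$. Under $\mathsf G$ and given $V$, the pair $(X_t,U)$ is Gaussian. Each coordinate pair has variances $1-\beta_t^2$ and $a(1-a)$, and covariance $-\beta_ta$. Since $a+\beta_t^2\le1/2$, the squared correlation is
$$\frac{\beta_t^2a}{(1-\beta_t^2)(1-a)}\le\beta_t^2 .$$
Apply (2) for each value of $(S,V)$ and average:
$$c_t\le2\,\mathrm{KL}(\mathsf Q_{X_t|U,S,V}\|\mathsf G_{X_t|U,V})+2\beta_t^2\,\mathrm{KL}(\mathsf Q_{U|S,V}\|\mathsf G_{U|V}).\tag{11}$$

The pair $(U,S)$ is a function of $X_{<t}$. Under $\mathsf G$, the pair $(X_t,V)$ depends on $X_{<t}$ only through $U$. By convexity, the first divergence in (11) is therefore at most $\mathrm{KL}(\mathsf Q_{X_t|X_{<t},V}\|\mathsf G_{X_t|X_{<t},V})$. By the chain rule, these terms sum over $t$ to at most $\kappa$.

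The same facts bound the second divergence:
$$\begin{aligned}
\mathrm{KL}(\mathsf Q_{U|S,V}\|\mathsf G_{U|V})&\le\mathrm{KL}(\mathsf Q_{U,V|S}\|\mathsf G_{U,V})\\
&=I(U;S)+\mathrm{KL}(\mathsf Q_{V|U,S}\|\mathsf G_{V|U})\\
&\le I(U;S)+\mathrm{KL}(\mathsf Q_{V|X_{<t}}\|\mathsf G_{V|X_{<t}})\ \le\ 2\epsilon_{t-1}+\kappa .
\end{aligned}$$
Using $\sum_{t\ge1}\beta_t^2\le1/4$ and (9),
$$\sum_tc_t\le\tfrac52\epsilon_T+4\sum_t\beta_t^2\epsilon_{t-1}.$$
By (8), the average over $\beta$ is at most $5\eta M+8T\eta^2M\le8\eta M$. With (10), this proves the lemma. ∎

### 5.2 Proof of Theorem 2

Restricting to $\lfloor r\rfloor$ coordinates changes only constants, so assume $r=d$. Rescale so that $\sigma=3$, and take $c$ small enough that $\alpha\le1/8$.

The bound $n\gtrsim(d+k)/\alpha^2$ is classical and holds without any memory limit. It follows for Gaussian data from Fano's inequality and a two-point test. We may therefore assume
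$$\vartheta\ge48,\qquad k\vartheta\ge d,$$
since otherwise the classical bound already implies the theorem.

Put $b=\lfloor\vartheta/2\rfloor\ge24$. Since $M\ge d$, we have $\vartheta^3\le d$. Also $\vartheta\le3b$. Hence
$$b^2\le d/4,\qquad b^3M\le d^2/8,\qquad d/b^2\le3k/b\le k/8,\qquad k\ge\vartheta^2.\tag{12}$$

**The hard laws.** For $|v|^2\le4d$, let
$$\mathcal D_v=(1-b^{-2})\,\mathcal N\big(-hv,\,(1-h^2)I\big)+b^{-2}\,\mathcal N\big((b-1)hv,\,(1-(b-1)^2h^2)I\big).$$
Its mean is $\mu_v=-(1-1/b)hv$, of norm at most $2$. Its second-moment matrix is at most $I+2h^2vv^\top\preceq9I$.

Put $q=(8\alpha)^2\le1$. Consider a sample that equals $X/\sqrt q$ with probability $q$, where $X\sim\mathcal D_v$, and equals $0$ otherwise. Its law belongs to $\mathcal P(3,d,3)$ and has mean $\sqrt q\,\mu_v$.

**Removing the zeros.** Let $g=\lceil2qn/b\rceil$. From the given algorithm we build one that reads $gb$ samples from $\mathcal D_v$.

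As part of $\omega$, draw the pattern of nonzero positions, conditioned on having at most $2qn$ of them. This event has probability at least $1/2$. Feed the scaled samples and the zeros to the given algorithm, and ignore leftover samples. Divide its output by $\sqrt q$.

The new algorithm has $M$ bits. For each $|v|^2\le4d$, it estimates $\mu_v$ within $1/8$ except with probability $2\delta$.

**Comparing the two laws.** Let $(\omega,\beta,V)$ be independent, with $V$ standard Gaussian. Run the new algorithm, and consider the event
$$E=\{\,|V|^2\le4d,\ \ |\hat\mu-\mu_V|>1/8\,\}.$$

Under i.i.d. sampling from $\mathcal D_v$, the probability that every group has exactly one sample from the second component is
$$\big(b^{-1}(1-b^{-2})^{b-1}\big)^g\ge(2b)^{-g}.$$
Conditioned on this, the stream has the planted law with random $\beta$. Therefore
$$\Pr\nolimits_{\rm planted}(E)\le2e^{-k}(2b)^g.\tag{13}$$

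Under the null law, $\hat\mu$ is independent of $V$. Among balls of a given radius, the centered one has the largest Gaussian measure. Hence
$$\Pr\nolimits_{\rm null}(E)\ge1-\Pr(|V|^2>4d)-\Pr(|V|^2\le d/16)\ge\tfrac12.\tag{14}$$

Split the stream into epochs of $\lfloor d/(4b^2)\rfloor\ge d/(8b^2)$ groups, the last possibly shorter. Each epoch satisfies $T\eta\le1/4$, and there are at most $1+8gb^2/d$ epochs.

Given $(\omega,\beta,V)$, the states at the ends of the epochs form a Markov chain under both laws. Their null law does not depend on $(\beta,V)$. So the chain rule and Lemma 9 bound the null-to-planted divergence of $(\omega,\beta,V,\text{final state})$ by
$$\Big(1+\frac{8gb^2}d\Big)\frac{8bM}d\le\frac d{b^2}+8g\le\frac k8+8g,$$
where we used (12).

By data processing, this divergence is at least $\Pr_{\rm null}(E)\log(1/\Pr_{\rm planted}(E))-\log2$. With (13) and (14),
$$\tfrac12\big(k-\log2-g\log(2b)\big)-\log2\le k/8+8g .$$
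Since $k\ge\vartheta^2\ge48^2$, this gives
$$g\ge\frac k{2(16+\log(2b))}\ge2 .$$
Finally, $2qn/b\ge g-1\ge g/2$. Therefore
$$n\ge\frac{gb}{4q}\gtrsim\frac{k\vartheta}{\alpha^2\log(2+\vartheta)} .$$
Combining this with the classical bound proves the theorem. ∎

## 6. What remains open

The two theorems differ by the word length and by the factor $\log(2+\vartheta)$. The lower bound concerns one pass and errors $\alpha\le c\sigma$. The algorithm takes $\sigma$, $r$ and $D$ as inputs. I do not give a version that both runs in polynomial time and stores all of its randomness within the memory bound.
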